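# The Hopf–Thurston conjecture for Kähler threefolds, and the Singer conjecture for good Kähler groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every compact aspherical Kähler threefold has non-positive Euler characteristic. No assumption is made on its curvature or fundamental group. The main step is the vanishing of square-integrable holomorphic 2-forms on the universal cover. We also prove the Singer conjecture, in every dimension, for compact aspherical Kähler manifolds whose fundamental group is residually finite and good in the sense of Serre.

## 1. Introduction

Let $X$ be a closed aspherical manifold of real dimension $2n$. The Hopf–Thurston (or Chern–Hopf–Thurston) conjecture says that $(-1)^n\chi(X)\ge0$. The stronger Singer conjecture says that the $\ell^2$-Betti numbers $b_j^{(2)}(\widetilde X)$ vanish for $j\ne n$. For Kähler $X$, Arapura, Maxim and Wang [AMW] conjectured the refinement $(-1)^{n-p}\chi(X,\Omega^p)\ge0$ for all $p$.

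### Previous results

In complex dimension two, the Kähler case of the Singer conjecture follows from work of Gromov; see [ADL]. A recent preprint [O] announces it for all closed aspherical real 4-manifolds. In complex dimension at least three, the results known to me need further hypotheses.

* Gromov [G] proved the Singer conjecture when the Kähler form has a bounded primitive on $\widetilde X$. Cao–Xavier [CX] and Jost–Zuo [JZ] allowed linear growth, which covers non-positive curvature.
* Di Cerbo–Lombardi [DL] proved it for varieties with semismall Albanese map and residually finite fundamental group. Arapura [A] proved related vanishing theorems for finite Albanese maps and generalized Kodaira fibrations.
* The sign of $\chi(X)$ is known for projective manifolds with nef cotangent bundle [LMW]. Deng–Wang [DW1] established it for aspherical projective manifolds whose fundamental group has a linear representation with finite kernel.
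* Deng–Wang [DW2] proved the vanishing of $L^2$ holomorphic forms below the top degree for projective manifolds with a generically large linear representation of the fundamental group.

See [D] for a recent survey.

### New results

Manifolds are connected, and dimensions of complex manifolds are complex dimensions. A Kähler form is called *aspherical* if its pullback to the universal cover is exact [DDJ]. Every Kähler form is aspherical if $\pi_2(X)=0$, and in particular if $X$ is aspherical.

**Theorem A.** *Let $X$ be a compact threefold with an aspherical Kähler form. Then $(-1)^{3-p}\chi(X,\Omega^p)\ge0$ for all $p$, and*
$$\chi(X)\le 2\chi(X,\mathcal O_X)\le0 .$$
*If $K_X$ is ample, then $\chi(X)\le -K_X^3/32<0$.*

This settles the Hopf–Thurston conjecture and its refinement above for all aspherical Kähler threefolds. The main ingredient holds in higher dimensions too.

**Theorem B.** *Let $X$ be a compact manifold of dimension $n\ge3$ with an aspherical Kähler form. Then every $L^2$ holomorphic 2-form on $\widetilde X$ is zero.*

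Our last result concerns all $\ell^2$-Betti numbers. A group $\Gamma$ is *good* if $H^*(\widehat\Gamma;F)\to H^*(\Gamma;F)$ is an isomorphism for every finite module $F$, where $\widehat\Gamma$ is the profinite completion.

**Theorem C.** *Let $X$ be a compact aspherical Kähler manifold of any dimension $n$. Assume one of the following.*

1. *The group $\pi_1(X)$ is residually finite and good.*
2. *The unit circle bundle of some ample line bundle on $X$ has residually finite fundamental group.*

*Then $b_j^{(2)}(\widetilde X)=0$ for $j\neq n$. In particular $(-1)^n\chi(X)\ge0$.*

We do not prove the Singer conjecture for arbitrary Kähler threefolds, nor the Hopf–Thurston conjecture for arbitrary Kähler manifolds of dimension at least four.

### Method

Part of our argument resembles the mechanism used by Davis, Januszkiewicz and Leary [DJL] for hyperplane complements. The complement of a central arrangement is a circle bundle, and a nontrivial character of the central circle kills cohomology. Since twisting preserves the Euler characteristic, vanishing for a generic twist determines its sign.

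We work with the central circle associated with the Kähler class. For Theorem A we twist by characters of this circle that tend to the trivial character. This kills Dolbeault cohomology above the middle degree. On a threefold, the only remaining term of the wrong sign comes from holomorphic 2-forms, and Theorem B removes it. For Theorem C we use characters of large finite order. They force cohomology below the middle degree to produce more torsion than a covering space can have.

The analytic form of the twist is Gromov's [G]. The proof of Theorem B borrows Demailly's idea of concentrating Monge–Ampère mass [De1]. Pairing $L^2$ holomorphic forms with plurisubharmonic functions appears in [JZ, DW2]. Section 4.1 adapts a Castelnuovo–de Franchis type argument familiar from the work of Gromov, Campana and Kollár; see [K].

## 2. Preliminaries

In Sections 2–5, $X$ is compact of dimension $n\ge3$, with an aspherical Kähler form. Put $M=\widetilde X$ and $\Gamma=\pi_1(X)$. The Kähler form on $M$ is
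$$\omega=d\beta,$$
with $\beta$ a smooth real 1-form. Nothing is assumed about the growth of $\beta$. Fix a compact set $Q$ with $\Gamma Q=M$.

Functions are integrated against $\omega^n$, and $|S|$ is the volume of $S$. We normalize
$$dd^c=i\partial\bar\partial,\qquad \Delta f=\operatorname{tr}_\omega dd^cf,\qquad |\nabla f|^2=\operatorname{tr}_\omega(df\wedge d^cf).$$
We abbreviate plurisubharmonic to psh. Standard facts about psh functions, coherent sheaves and complete Kähler manifolds can be found in [De2].

**Cutoffs.** There is a smooth proper function $\rho:M\to[0,\infty)$ with bounded gradient and Hessian. To obtain it, interpolate the word length on $\Gamma$ by an equivariant partition of unity. Composing $\rho-j$ with a fixed cutoff gives compactly supported functions $0\le\eta_j\nearrow1$. Their first and second derivatives are uniformly bounded, and on each compact set they eventually equal $1$.

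**Lemma 2.1.** *Put $r=2n/(n-1)$. The manifold $M$ has infinite volume, and $\|f\|_r\le C\|\nabla f\|_2$ for compactly supported Lipschitz functions $f$.*

*Proof.* Since $\omega$ is exact on $M$, its class on $X$ comes from $H^2(\Gamma;\mathbb R)$. Its $n$th power is nonzero, so $H^{2n}(\Gamma;\mathbb R)\neq0$.

If $\Gamma$ is virtually nilpotent, its Hirsch length is therefore at least $2n$, and its balls of radius $R$ have at least $cR^{2n}$ elements. Otherwise the same lower bound follows from Gromov's polynomial growth theorem, in the form of [vdDW]. Varopoulos's theorem says that a Galois cover of a closed real $N$-manifold, $N>2$, whose deck group has growth at least $cR^N$ satisfies the Sobolev inequality with exponent $2N/(N-2)$ [VSC, CS]. Take $N=2n$. ∎

**Lemma 2.2.** *Let $f\le0$ be smooth, bounded and integrable, with bounded gradient and $\Delta f\in L^1$. Then for $k>0$,*
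$$\|\max(f,-k)\|_r^2\le Ck\|\Delta f\|_1,$$
*where $C$ depends only on $(M,\omega)$.*

*Proof.* Put $g=\max(f,-k)$. Then
$$\int\eta_j|\nabla g|^2=-\int\eta_j g\,\Delta f-\int g\langle\nabla\eta_j,\nabla f\rangle .$$
The last integral tends to zero, so $\|\nabla g\|_2^2\le k\|\Delta f\|_1$. Since $g\in L^2$, we can apply Lemma 2.1 to $\eta_jg$ and pass to the limit. ∎

**Holomorphic 2-forms.** Let $V$ be the Hilbert space of $L^2$ holomorphic 2-forms on $M$. Its elements are harmonic, hence closed, because $M$ is complete and Kähler. They tend to zero at infinity by the mean value inequality. For $h\in V$ put
$$T_h=h\wedge\bar h\wedge\omega^{n-3}.$$
This is a closed, positive, integrable $(n-1,n-1)$-form. For a $(1,0)$-covector $\xi$,
$$i\xi\wedge\bar\xi\wedge T_h=c_n|\xi\wedge h|^2\omega^n,\qquad \omega\wedge T_h=c_n'|h|^2\omega^n, \tag{1}$$
with positive constants $c_n,c_n'$.

**Lemma 2.3.** *Let $0\ne h\in V$, and let $f\ge0$ be bounded, measurable and compactly supported. If the current $fT_h$ is closed, then $f=0$ almost everywhere.*

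*Proof.* We have $\int fT_h\wedge\omega=\int fT_h\wedge d\beta=0$. By (1), $T_h\wedge\omega$ is positive almost everywhere. ∎

**Lemma 2.4.** *If $v$ is a bounded psh function on $M$ and $h\in V$, then $dv\wedge T_h=0$ almost everywhere.*

*Proof.* We may assume $v\ge0$. Such a function lies in $W^{1,2}_{\rm loc}$ and satisfies $dd^c(v^2)\ge2\,dv\wedge d^cv$. Since $T_h$ is closed, positive and integrable,
$$0\le 2\int\eta_j\,dv\wedge d^cv\wedge T_h\le\int v^2\,dd^c\eta_j\wedge T_h\longrightarrow0 .$$
By (1), $\partial v\wedge h=0$ almost everywhere. This equation and its conjugate give the claim. ∎

## 3. Concentrating Monge–Ampère mass

Fix a relatively compact coordinate ball $B\subset M$. Choose $\zeta\in C_c^\infty(M)$ with $0\le\zeta\le1$ and $\zeta=1$ on $B$, and put $m=\int\zeta$. Traces, determinants and eigenvalues of $(1,1)$-forms are taken with respect to $\omega$.

**Proposition 3.1.** *For each $A\ge1$ there is a smooth, bounded, integrable function $\phi\le0$ with bounded gradient such that $\Theta=\omega+dd^c\phi$ is positive and*
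$$\int_M|\Delta\phi|\le2nmA,\qquad \int_B(\det\Theta)^{1/n}\ge\tfrac12A^{1/n}|B| . \tag{2}$$

We use the following theorem of Cheng and Yau [CY, §4]. On a complete Kähler manifold of bounded geometry, let $F$ be smooth and bounded together with its derivatives, and let $\varepsilon>0$. Then
$$(\omega+dd^c\phi)^n=e^{\varepsilon\phi+F}\omega^n$$
has a smooth solution with bounded $C^2$ norm, such that $\omega+dd^c\phi$ is uniformly equivalent to $\omega$. This applies to $M$ because it covers a compact manifold.

*Proof.* For $\varepsilon>0$, to be chosen at the end, solve
$$\Theta^n=e^{w}(1+A\zeta)\,\omega^n,\qquad w=\varepsilon\phi .$$
Define an operator $\mathcal L$ by
$$(\mathcal Lf)\,\omega^n=dd^cf\wedge\sum_{j=0}^{n-1}\Theta^j\wedge\omega^{n-1-j}.$$
It is uniformly elliptic with bounded coefficients. The sum is a closed form, so $\mathcal L$ is of divergence form and formally self-adjoint. The equation becomes
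$$\mathcal L\phi=e^w(1+A\zeta)-1. \tag{3}$$

*Step 1: pointwise bounds.* If $f$ is smooth and bounded above, let $x_k$ maximize $f-\rho/k$. Then
$$f(x_k)\to\sup f,\qquad \limsup_k\mathcal Lf(x_k)\le0. \tag{4}$$
Applying this to $\phi$ and $-\phi$, and using (3), gives
$$-\log(1+A)\le w\le0. \tag{5}$$

*Step 2: $\phi$ is integrable.* Put $a=\varepsilon/(1+A)$. By (5), $1-e^w\ge|w|e^w\ge a|\phi|$. Hence
$$\mathcal L(-\phi)\ge a(-\phi)-A\zeta .$$
Exhaust $M$ by smooth relatively compact domains $D_j$, and solve $(a-\mathcal L)\psi_j=A\zeta$ on $D_j$ with zero boundary values. By the maximum principle, $0\le\psi_j\le A/a$ and the sequence increases. The divergence theorem gives $\int_{D_j}\mathcal L\psi_j\le0$, so $a\int\psi_j\le mA$.

The limit $\psi$ is therefore a smooth, bounded, integrable solution of $(a-\mathcal L)\psi=A\zeta$. The bounded function $f=-\phi-\psi$ satisfies $\mathcal Lf\ge af$, so $f\le0$ by (4). Thus $|\phi|\le\psi$ and $\phi\in L^1$.

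*Step 3: the first estimate.* By (3) and Step 2, $\mathcal L\phi\in L^1$. Also $\int\eta_j\mathcal L\phi=\int\phi\,\mathcal L\eta_j\to0$. Therefore
$$\int(1-e^w)=A\int\zeta e^w\le mA .$$
The arithmetic–geometric mean inequality gives
$$n+\Delta\phi\ge n(\det\Theta)^{1/n}\ge ne^{w/n}\ge ne^w .$$
So the negative part of $\Delta\phi$ has integral at most $nmA$. Since $\int\eta_j\Delta\phi=\int\phi\,\Delta\eta_j\to0$, the positive part has the same integral. This proves the first estimate in (2), for every $\varepsilon$.

*Step 4: the second estimate.* By (5), Step 3 and Lemma 2.2,
$$\|w\|_r^2\le C\log(1+A)\cdot 2nmA\,\varepsilon .$$
For fixed $A$, choose $\varepsilon$ so small that $\int_B|w|\le|B|/2$. On $B$ we have
$$(\det\Theta)^{1/n}\ge A^{1/n}e^w\ge A^{1/n}(1-|w|).$$
Integration finishes the proof. ∎

## 4. Proof of Theorem B

Suppose $V\ne0$, and put $V_x=\{h(x):h\in V\}$. In each of two cases we construct a function that contradicts Lemma 2.3.

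### 4.1. The case where $\dim V_x\le1$ for every $x$

Choose an orthonormal basis $h_0,h_1,\dots$ of $V$. The Bergman function $b=\sum|h_j|^2$ is smooth and $\Gamma$-invariant. Its zero set $Z$ is a proper analytic subset. On $M\setminus Z$ define
$$F=|h_0|^2/b\in[0,1].$$

Near a point of $M\setminus Z$, some $h_k$ is nowhere zero, and $h_j=f_jh_k$ with $f_j$ holomorphic. All these forms are closed, so $df_j\wedge h_k=0$. We have $F=|f_0|^2/\sum|f_j|^2$, and the series can be differentiated term by term. Hence $\partial F\wedge h_0=0$, and
$$dF\wedge T_{h_0}=0\quad\text{on }M\setminus Z. \tag{6}$$

We claim that there are a compact set $Q'$ and a constant $C$ such that
$$|h(x)|^2\le C\,b(x)\sup_{Q'}|h|^2\qquad(x\in Q,\ h\in V). \tag{7}$$
Let $\mathcal E\subset\Omega^2_M$ be the subsheaf generated by $V$. By the strong Noetherian property it is coherent, and on a small ball $U$ about any point it is generated by finitely many $g_1,\dots,g_l\in V$. The space $\mathcal E(U)$ is closed in the Fréchet space $\Omega^2(U)$. By Cartan's Theorem B, the map $\mathcal O(U)^l\to\mathcal E(U)$ is onto.

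Given $U'\Subset U$, the open mapping theorem now provides $U''\Subset U$ and $C$ such that each $h\in V$ can be written on $U$ as
$$h=\sum a_ig_i,\qquad \sup_{U'}|a_i|\le C\sup_{U''}|h|.$$
Since $|g_i|^2\le\|g_i\|_2^2\,b$, covering $Q$ by finitely many such $U'$ proves (7).

Apply (7) to $\gamma^*h_0$ for $\gamma\in\Gamma$. It gives $F\le C\sup_{\gamma Q'}|h_0|^2$ on $\gamma Q\setminus Z$. Hence $F$ tends to zero at infinity in $M$.

Choose a smooth function $\theta\ge0$ that vanishes near $0$ and is positive at some value of $F$. Then $f=\theta(F)$ is bounded, has compact support in $M$, and is positive on a nonempty open set. By (6), $fT_{h_0}$ is closed outside $Z$.

It is also closed across $Z$. Indeed, its coefficients are bounded and $Z$ has real codimension at least two. So, on compact sets, the gradients of the usual cutoffs around $Z$ tend to zero in $L^1$. This contradicts Lemma 2.3.

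### 4.2. The case where $\dim V_x\ge2$ for some $x$

Choose $h_1,h_2\in V$ that are linearly independent at $x$, and put $T=T_{h_1}+T_{h_2}$.

*Step 1: the trace of $\Theta$ concentrates.* The space of $(1,0)$-covectors $\xi$ at $x$ with $\xi\wedge h_1=\xi\wedge h_2=0$ has dimension at most one. If it contained independent $\xi,\xi'$, then both $h_i(x)$ would be multiples of $\xi\wedge\xi'$.

By (1), the semipositive Hermitian form $\xi\mapsto i\xi\wedge\bar\xi\wedge T/\omega^n$ therefore has at least $n-1$ eigenvalues bounded below by some $c>0$ on a ball $B$ about $x$. Consequently, for a positive $(1,1)$-form $\Theta$ with eigenvalues $\lambda_1\ge\dots\ge\lambda_n$,
$$\Theta\wedge T\ge c\,\sigma\,\omega^n\quad\text{on }B,\qquad \sigma:=\lambda_2+\dots+\lambda_n. \tag{8}$$
Here we use that the trace of $\Theta$ on any hyperplane is at least $\sigma$.

For this ball, take $\phi_A$ and $\Theta_A$ from Proposition 3.1. Since
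$$\int\eta_j\,dd^c\phi_A\wedge T=\int\phi_A\,dd^c\eta_j\wedge T\longrightarrow0,$$
we have $\int\Theta_A\wedge T=\int\omega\wedge T<\infty$. By (8), $\int_B\sigma_A$ is bounded independently of $A$.

Now $\det\Theta_A\le(\operatorname{tr}\Theta_A)\,\sigma_A^{\,n-1}$. Thus (2) and Hölder's inequality give
$$\tfrac12A^{1/n}|B|\le\Big(\int_B\operatorname{tr}\Theta_A\Big)^{1/n}\Big(\int_B\sigma_A\Big)^{(n-1)/n}.$$
It follows that
$$\int_B\operatorname{tr}\Theta_A\ge c_1A, \tag{9}$$
with $c_1>0$ independent of $A$.

*Step 2: a negative psh function.* Put $u_A=\phi_A/A$. By (2) and Lemma 2.2,
$$u_A\le0,\qquad dd^cu_A\ge-\omega/A,\qquad \|\max(u_A,-1)\|_r\le C,$$
with $C$ independent of $A$. As $M$ has infinite volume, the last bound prevents $u_A$ from tending to $-\infty$ locally uniformly. By the compactness theorem for quasi-psh functions, along some sequence $A\to\infty$ the functions $u_A$ converge in $L^1_{\rm loc}$ and almost everywhere to a psh function $u\le0$.

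By (9),
$$\int u\,\Delta\zeta=\lim\frac1A\int\zeta\,(\operatorname{tr}\Theta_A-n)\ge c_1>0 .$$
So $u$ is nonconstant, and the maximum principle gives $u<0$ everywhere. By Fatou's lemma, $\max(u,-1)\in L^r$. Hence
$$|\{u<-\delta\}|<\infty\qquad\text{for every }\delta>0. \tag{10}$$

*Step 3: cutting off by translates of $u$.* By upper semicontinuity, there is $\delta>0$ with $u\le-2\delta$ on $Q$. Put
$$S=\{u<-\delta\},\qquad v=\max(u+2\delta,0),\qquad f_\gamma=\min\big(1,\ \delta^{-1}v\circ\gamma^{-1}\big)\quad(\gamma\in\Gamma).$$
Then $0\le f_\gamma\le1$, with $f_\gamma=0$ on $\gamma Q$ and $f_\gamma=1$ outside $\gamma S$.

Each $v\circ\gamma^{-1}$ is bounded and psh. By Lemma 2.4 and the chain rule, $f_\gamma\in W^{1,2}_{\rm loc}$ and $df_\gamma\wedge T_{h_1}=0$. By the Leibniz rule, $T_{h_1}$ multiplied by any finite product of the $f_\gamma$ is a closed current.

The translates of $B$ have bounded overlap, so (10) gives
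$$\sum_{\gamma}|B\cap\gamma S|=\sum_\gamma|\gamma^{-1}B\cap S|<\infty .$$
Choose a finite set $\Lambda\subset\Gamma$ with $\sum_{\gamma\notin\Lambda}|B\cap\gamma S|<|B|$, and define
$$f=\prod_{\gamma\notin\Lambda}f_\gamma .$$
By dominated convergence, $fT_{h_1}$ is closed. The function $f$ vanishes outside the compact set $\Lambda Q$, and it equals $1$ on a subset of $B$ of positive measure. This contradicts Lemma 2.3 and proves Theorem B. ∎

## 5. Twisting by the central circle: proof of Theorem A

For $t\in\mathbb R$, let $L_t$ be the trivial Hermitian line bundle on $M$ with connection $d-it\beta$. Its curvature is $-it\omega$, so it is a holomorphic line bundle, positive for $t>0$.

Since $M$ is simply connected, $\gamma^*\beta-\beta=d\tau_\gamma$ for each $\gamma\in\Gamma$. The operator $s\mapsto e^{-it\tau_\gamma}\gamma^*s$ preserves the metric and the connection. Thus a central extension of $\Gamma$ by the circle acts on $L_t$.

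Let $\mathcal H_t^{p,q}$ be the space of $L^2$ harmonic $L_t$-valued $(p,q)$-forms for the Dolbeault Laplacian. For an orthonormal basis $(s_j)$ of this space, the function $\sum|s_j|^2$ descends to $X$. Denote its integral over $X$ by $h^{p,q}(t)\ge0$.

Gromov's twisted version of Atiyah's $L^2$-index theorem ([G, §2.3]; see also [B, Ch. 8]) states that
$$\sum_q(-1)^qh^{p,q}(t)=\int_X\operatorname{ch}(\Omega^p_X)\,e^{t[\omega]/2\pi}\operatorname{td}(X)=:P_p(t). \tag{11}$$
This theorem uses the cocompact action just described and requires no bound on $\beta$. The function $P_p$ is a polynomial, and $P_p(0)=\chi(X,\Omega^p)$.

On the complete manifold $M$, the Bochner–Kodaira–Nakano identity gives
$$\|\bar\partial_ts\|^2+\|\bar\partial_t^*s\|^2\ge t(p+q-n)\|s\|^2 .$$
Hence
$$h^{p,q}(t)=0\qquad\text{for }t>0,\ p+q>n. \tag{12}$$

**Lemma 5.1.** *We have $h^{2,0}(t)\to0$ as $t\to0$.*

*Proof.* Put
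$$\mu(t)=\sup\{|s(x)|^2: x\in Q,\ s\in\mathcal H^{2,0}_t,\ \|s\|_2\le1\}.$$
Then $h^{2,0}(t)\le\binom n2|Q|\,\mu(t)$, so it suffices to show that $\mu(t)\to0$.

Otherwise there are $t_k\to0$ and $s_k\in\mathcal H^{2,0}_{t_k}$ with $\|s_k\|_2\le1$ and $\sup_Q|s_k|\ge c>0$. As ordinary $(2,0)$-forms, they satisfy
$$\bar\partial s_k=it_k\,\beta^{0,1}\wedge s_k .$$
The coefficients $t_k\beta$ tend to zero smoothly on compact sets. By interior elliptic estimates, a subsequence of $(s_k)$ converges smoothly on compact sets. The limit is holomorphic, is nonzero somewhere on $Q$, and has $L^2$ norm at most one. This contradicts Theorem B. ∎

Now let $n=3$. By (11) and (12), for $t>0$,
$$P_3(t)=h^{3,0}(t)\ge0,\qquad P_2(t)=h^{2,0}(t)-h^{2,1}(t)\le h^{2,0}(t).$$
Letting $t\to0$ and using Lemma 5.1 gives
$$\chi(X,\Omega^3)\ge0,\qquad\chi(X,\Omega^2)\le0 .$$
By Serre duality, $\chi(X,\mathcal O_X)=-\chi(X,\Omega^3)\le0$ and $\chi(X,\Omega^1)=-\chi(X,\Omega^2)\ge0$. Therefore
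$$\chi(X)=\sum_p(-1)^p\chi(X,\Omega^p)=2\chi(X,\mathcal O_X)-2\chi(X,\Omega^1)\le2\chi(X,\mathcal O_X)\le0 .$$

Finally, Riemann–Roch gives $\chi(X,\mathcal O_X)=-K_X\cdot c_2/24$. If $K_X$ is ample, Yau's inequality [Y] gives $K_X^3\le\frac83K_X\cdot c_2$. Hence $\chi(X)\le-K_X^3/32$. ∎

## 6. Characters of finite order: proof of Theorem C

This section is independent of Sections 2–5. Let $(X,\omega)$ be any compact Kähler manifold of dimension $n$. Call $e\in H^2(X;\mathbb Z)$ a *Lefschetz class* if, on every finite cover $Y$ of $X$, the map
$$e\cup{}:H^j(Y;\mathbb R)\to H^{j+2}(Y;\mathbb R)$$
is injective for all $j<n$. Ample classes are Lefschetz classes, by the hard Lefschetz theorem.

**Lemma 6.1.** *Every compact Kähler manifold has a Lefschetz class.*

*Proof.* Choose a closed real 2-form $\alpha$ such that $[\omega+\alpha]$ is rational and $|\alpha\wedge a|\le\frac12|a|$ pointwise for all forms $a$. Let $a$ be a harmonic form of degree $j<n$ on a finite cover. Then $\omega\wedge a$ is harmonic and $\|\omega\wedge a\|\ge\|a\|$. So the harmonic projection of $(\omega+\alpha)\wedge a$ has norm at least $\frac12\|a\|$. A nonzero integral multiple of $[\omega+\alpha]$ is the required class. ∎

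Fix a Lefschetz class $e$, and let $E\to X$ be the circle bundle with Euler class $e$.

**Proposition 6.2.** *There is a constant $C$, depending only on $E$, with the following property. Let $Y\to X$ be a cover of finite degree $d$, and let $E_Y$ be the pullback of $E$. Suppose some homomorphism $\pi_1(E_Y)\to\mathbb Z/m$, with $m\ge2$, sends the fibre to $1$. Then*
$$b_j(Y)\le\frac{Cd}{\log m}\qquad(j\ne n).$$

*Proof.* By Poincaré duality we may assume $j<n$. Consider the Gysin sequence
$$H^1(E_Y;\mathbb Z/m)\to H^0(Y;\mathbb Z/m)\xrightarrow{\ e\ }H^2(Y;\mathbb Z/m).$$
By hypothesis the first map is onto. So $e$ vanishes modulo $m$ on $Y$, and $e=me'$ for some $e'\in H^2(Y;\mathbb Z)$.

Put $H=H^j(Y;\mathbb Z)$. The integral Gysin sequence embeds $H^{j+2}(Y;\mathbb Z)/eH$ in $H^{j+2}(E_Y;\mathbb Z)$. This quotient contains the finite group $e'H/me'H$. Since $e$ is a Lefschetz class, $e'H$ has rank $b_j(Y)$. Thus
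$$|\operatorname{tors}H^{j+2}(E_Y;\mathbb Z)|\ge m^{b_j(Y)}. \tag{13}$$

For an upper bound we use the standard determinant estimate, usually attributed to Gabber and Soulé. Triangulate $E$ with $N$ simplices and lift the triangulation to $E_Y$. Each boundary matrix has at most $Nd$ columns, each of Euclidean length at most $\sqrt{2n+2}$. The torsion subgroup of its cokernel has order equal to the greatest common divisor of its largest nonzero minors, where largest refers to the size of the submatrix. Hadamard's inequality and the universal coefficient theorem therefore give
$$|\operatorname{tors}H^{j+2}(E_Y;\mathbb Z)|\le(2n+2)^{Nd/2}.$$
Comparison with (13) proves the proposition. ∎

**Theorem 6.3.** *Suppose $X$ is aspherical and $G=\pi_1(E)$ is residually finite. Then $b_j^{(2)}(\widetilde X)=0$ for $j\neq n$.*

*Proof.* Put $\Gamma=\pi_1(X)$. There is a central extension
$$1\to\langle z\rangle\cong\mathbb Z\to G\to\Gamma\to1 .$$
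Choose a decreasing sequence of finite-index normal subgroups $N_k\subset G$ with trivial intersection. The order $m_k$ of $z$ in $G/N_k$ tends to infinity.

Let $\Gamma_k$ be the image of $N_k$ in $\Gamma$, and let $X_k$ be the corresponding cover. Then $\pi_1(E_{X_k})=N_k\langle z\rangle$. Its quotient by $N_k$ is cyclic of order $m_k$, generated by $z$. By Proposition 6.2,
$$\frac{b_j(X_k)}{[\Gamma:\Gamma_k]}\longrightarrow0\qquad(j\ne n).$$
If $\bigcap\Gamma_k=1$, Lück's approximation theorem [L] identifies this limit with $b_j^{(2)}(\widetilde X)$, and we are done.

Otherwise, lift a nontrivial element of $\bigcap\Gamma_k$ to $g\in G$. In every $G/N_k$ the image of $g$ is a power of $z$, hence central. So $g$ is central in $G$, and $\Gamma$ has nontrivial centre. Since $\Gamma$ is torsion-free, its centre is infinite. By Cheeger–Gromov [CG], a group with an infinite amenable normal subgroup has all $\ell^2$-Betti numbers zero. As $X$ is aspherical, this finishes the proof. ∎

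*Proof of Theorem C.* Case 2 is Theorem 6.3 for an ample class.

In case 1, choose $e$ by Lemma 6.1. By goodness, for every $m\ge2$ the reduction of $e$ modulo $m$ is pulled back from a finite quotient of $\Gamma$. Hence $G$ maps to a finite group in which $z$ has order $m$. These maps detect all nontrivial powers of $z$. Finite quotients of $\Gamma$ detect all other nontrivial elements of $G$. So $G$ is residually finite, and Theorem 6.3 applies.

In both cases $\chi(X)=\sum_j(-1)^jb_j^{(2)}(\widetilde X)=(-1)^nb_n^{(2)}(\widetilde X)$. ∎
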